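\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\begin{document}

\title{Multi-d Isothermal Euler Flow: Converging shocks and blowup of both density and velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that radial isothermal flows with bounded data and positive pressure can develop unbounded velocity as well as unbounded density. In dimensions $n=2,3$ this happens in the diaphragm problem: the gas is initially at rest, with one constant density inside a ball and \emph{any} larger one outside. The converging shock reaches the origin before any other shock forms. Its Mach number at radius $R$ is
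\[(n-1)\log(1/R)-3\log\log(1/R)+\mathrm{const}+o(1),\]
and the flow continues past collapse with one expanding shock. We determine the leading behavior of the flow at and after collapse; it does not depend on the data. The same conclusions hold for an open set of data in every dimension $n\ge2$.

The unbounded isothermal flows of Jenssen and Tsikkou are similarity solutions with bounded velocity, obtained for $n=2,3$ under a sign condition on the exponent. We also construct such flows in all dimensions, for the full, sharp range of exponents.
\end{abstract}

\maketitle
\tableofcontents

\section{Equations}

Isothermal flow of an ideal gas in $\RR^n$, $n\geq 2$, is governed by
\begin{equation}\label{euler}
\rho_t+\dv(\rho\bu)=0,\qquad (\rho\bu)_t+\dv(\rho\bu\otimes\bu)+\nabla p=0,\qquad p=a^2\rho .
\end{equation}
We rescale time so that $a=1$, and consider radial flows: $\rho=\rho(t,r)$ and $\bu=u(t,r)\bx/r$, with $r=|\bx|$. Put
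\[m=n-1,\qquad h=\log\rho,\qquad v=-u,\]
so that $v$ is the inward speed. Differentiation along 1- and 2-characteristics is denoted by
\[D_1=\partial_t-(v+1)\partial_r,\qquad D_2=\partial_t-(v-1)\partial_r.\]
Where the flow is smooth, \eqref{euler} is equivalent to
\begin{equation}\label{hv}
D_1(h+v)=\frac{mv}{r}=D_2(h-v).
\end{equation}
It is useful to absorb the area factor into the density. With
\[\sigma=h+m\log r,\qquad z=\sigma+v,\qquad w=\sigma-v,\qquad P=z_r,\qquad Q=w_r,\]
we have $v_r=\frac12(P-Q)$ and
\begin{gather}
D_1z=-\frac mr,\qquad D_2w=\frac mr,\label{zw}\\
D_1P=\tfrac12(P-Q)P+\frac m{r^2},\qquad D_2Q=\tfrac12(P-Q)Q-\frac m{r^2}.\label{PQ}
\end{gather}
Since $D_2=D_1+2\partial_r$, we also have
\begin{equation}\label{cross}
D_1v=Q-\frac mr,\qquad D_2v=P-\frac mr,\qquad D_2\sigma=P.
\end{equation}

\section{Rankine-Hugoniot and entropy conditions}

For a shock of speed $c$, with inner and outer states marked $-$ and $+$, the jump conditions are
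\begin{equation}\label{RH}
(u_+-c)(u_--c)=1,\qquad \rho_+(u_+-c)=\rho_-(u_--c).
\end{equation}
Lax's entropy condition is $u_--c>1$ for a 1-shock and $c-u_+>1$ for a 2-shock.

\subsection{A shock converging into a gas at rest}
Let a 1-shock $r=R(t)$ move into the state $(\rho,u)=(1,0)$ with Mach number $M=-\dot R>1$. Just behind it, $\rho=M^2$ and $v=M-1/M$. Thus
\[z=f(M)+m\log R,\qquad w=-g(M)+m\log R,\]
where
\[f(M)=M-\tfrac1M+2\log M,\qquad g(M)=M-\tfrac1M-2\log M>0.\]
Along the shock,
\begin{equation}\label{ddt}
\tfrac d{dt}=D_1+\big(1-\tfrac1M\big)\partial_r=D_2-\big(1+\tfrac1M\big)\partial_r .
\end{equation}
Set $s=\log(1/R)$, so that $ds=M\,dt/R$. Applying \eqref{ddt} to $z$ and $w$ gives
\begin{align}
\frac{dM}{ds}&=\frac{M(M-1)}{(M+1)^2}\Big(m+\frac{RP}{M}\Big),\label{Mode}\\
Q&=\frac{mM}{R}+\Big(\frac{M-1}{M+1}\Big)^3\Big(P+\frac{mM}{R}\Big).\label{Qsh}
\end{align}

\subsection{Initial data and local solutions}
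We take $(\rho,u)=(1,0)$ for $r<1$ and $(\rho,u)=(\rho_0,u_0)$ for $r>1$. Here $\rho_0>0$ and $u_0$ are $C^\infty$ on $[1,\infty)$, $u_0$ is bounded, and so is each derivative of $u_0$ and of $\log\rho_0$. Define $M_0$ by $f(M_0)=\log\rho_0(1)-u_0(1)$. Two classes of data are treated.
\begin{itemize}
\item[(I)] \emph{The diaphragm problem:} $n=2$ or $3$, $u_0\equiv0$, and $\rho_0$ is any constant larger than $1$.
\item[(II)] \emph{Strong jumps:} $n\ge2$ is arbitrary, and
\[M_0>M_*,\qquad \rho_0(1)>M_0^2,\qquad \sup\big(|(\log\rho_0)'|+|u_0'|\big)<M_0/20,\]
where $M_*=M_*(n)$ is a large constant.
\end{itemize}
Class (II) is open with respect to the $C^1$ norm of $(\log\rho_0,u_0)$. It contains data of finite mass and energy.

In both classes $M_0>1$ and $\rho_0(1)>M_0^2$. So the planar Riemann problem at $r=1$ is solved by a 1-shock of Mach number $M_0$ and a 2-rarefaction. We use the following classical facts; see \cite{LY}, and \cite{Ma} for smooth flow near $r=0$.
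\begin{itemize}
\item[(L1)] For a short time there is a unique piecewise smooth solution, with a 1-shock $r=R(t)$ and a centered fan of 2-characteristics. For $r>R(t)$ the flow and $P$ are continuous, and the flow is smooth except across the two edges of the fan. As $t\downarrow0$ the flow near $r=1$ is asymptotic to the planar Riemann solution: $P$ is bounded, $Q$ is bounded outside the fan, and $tQ\to2$ inside it.
\item[(L2)] A piecewise smooth solution with one shock can be continued, with the same structure, as long as $v$ and the first derivatives of $h,v$ stay bounded, the shock stays away from $r=0$, and Lax's condition holds uniformly. The same is true in domains of determinacy, and for the problem behind a shock when the state ahead is a prescribed smooth function.
\end{itemize}

\section{Converging-diverging isothermal flows}

Jenssen and Tsikkou \cite{JT} proved that \eqref{euler} has unbounded radial weak solutions for $n=2,3$. Theirs are similarity flows. A continuous wave focuses at the origin, the density at collapse is proportional to $r^\beta$, and a shock is reflected. The exponent lies in $(1-n,0)$ and must satisfy an additional sign condition, which they verify for particular values. The velocity stays bounded and the total mass is infinite.

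Their work was motivated by Guderley's flow \cite{Gu} for the full Euler system, in which a shock enters a gas at rest and the velocity blows up. That gas has zero pressure. We ask for an isothermal flow with the following properties:
\begin{itemize}
\item[(A)] a shock converges into a uniform gas at rest;
\item[(B)] the pressure is locally bounded away from zero;
\item[(C)] the flow extends beyond collapse as an entropy solution.
\end{itemize}

\emph{Our main goal is to show that all data in classes \emph{(I)} and \emph{(II)} generate flows satisfying \emph{(A)--(C)}, in which both density and velocity blow up at explicit, universal rates.} These flows are not of similarity type. We know of no earlier isothermal flow with bounded data and unbounded velocity.

For adiabatic exponents $\gamma>1$ much has been proved since \cite{JT}. Continuous blowup with positive pressure is established in \cite{JT2,JT3}, and smooth implosions in \cite{MRRS,BCG,CSV}. Those of \cite{CSV} are continued past collapse in \cite{CCSV}. For Guderley's flow and its reflected shock see \cite{JLS}. Closest to our setting is the theorem of Cialdea \cite{Ci}: for $n=3$ and $1<\gamma\le\frac53$, Guderley's flow is stable up to collapse under small radial perturbations, which may include a small counter-pressure. All of these results are built on a similarity profile. Here the initial shock may be arbitrarily weak, and it must be followed through the acoustic, intermediate and hypersonic regimes.

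The diaphragm problem has been a numerical test case since \cite{Pa}. Deleting $P$ from \eqref{Mode} gives the approximate rule of Chester, Chisnell and Whitham \cite{Ch,Wh}, which predicts logarithmic growth of $M$. Before collapse our task is to control the deleted term. We do so with the Riccati equations \eqref{PQ}, following Lax \cite{La}; see \cite{CEHS} for invariant regions of gradients in expanding radial flow. After collapse the flow is a slowly varying version of Noh's \cite{No}. There we estimate time derivatives first and recover space derivatives from the equations, as is customary at low Mach number \cite{Sc}.

Sections \ref{before} and \ref{after} construct the flow before and after collapse. Section \ref{sim} treats similarity flows. Section \ref{weak} shows that all these flows are weak solutions and states the results, Theorems \ref{main} and \ref{simthm}. Section \ref{final} discusses optimality and what remains open.

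\section{Construction of the flow up to collapse}\label{before}

\subsection{The diaphragm problem}

\begin{claim}\label{dia}
For data in class \emph{(I)} the solution in \emph{(L1)} persists until $R$ reaches zero. It satisfies
\[v\ge0,\qquad Q>0,\qquad 0<P\le\frac{2m}{(2+v)r}\qquad\text{for } r>R(t),\]
and $M\to\infty$ as $R\to0$.
\end{claim}

\begin{proof}
Write $h_*=\log\rho_0$. For $r>1+t$ the gas is undisturbed and $P=Q=m/r$. Let $\Sigma=\{R(t)\le r\le1+t\}$. Every 1-characteristic in $\Sigma$ enters through the outer edge $r=1+t$. By \eqref{PQ}, $P$ stays positive along it. Hence $M$ increases, and $Q\ge mM/R$ on the shock.

By (L1), the inequalities $v\ge0$ and $Q\ge0$ hold for small $t$. Suppose that they hold up to time $t_1$.

\emph{Step 1: upper bound on $P$.} With $\hat P=rP$ and $\hat Q=rQ$,
\begin{equation}\label{hatP}
rD_1\hat P=-(1+v)\hat P+\tfrac12\hat P(\hat P-\hat Q)+m,\qquad rD_1v=\hat Q-m.
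\end{equation}
Thus $\Theta=(2+v)\hat P-2m$ satisfies
\[rD_1\Theta=\Big[\frac{\hat P-\hat Q}2-1-v+\frac{\hat Q}{2+v}\Big]\Theta-mv\Big(1+\frac{\hat Q}{2+v}\Big).\]
As $\Theta=0$ on the outer edge, $\Theta\le0$ in $\Sigma$. In particular $\hat P\le m$ and $D_2v\le0$.

\emph{Step 2: the 2-characteristics.} A 2-characteristic in $\Sigma$ leaves the shock at a time $t_0$, or belongs to the fan, in which case we set $t_0=0$. Let
\[\mu=M(t_0),\qquad R_0=R(t_0),\qquad x=\mu(t-t_0)/R_0.\]
Since $M$ increases and $R>0$, we have $x<1$. Along the characteristic $v\le\mu-1/\mu$, and so
\[r\ge\frac{R_0}{\mu}L(x),\qquad L(x)=\mu(1-x)+\Big(1+\frac1\mu\Big)x.\]
We claim that $\int_0^1dx/L\le\log2$. If $\mu\ge2$, then $L\ge2-x$. If $1<\mu<2$, then $L\ge\mu(1-x)+(3-\mu)x$. The range of this linear function is contained in $[1,2]$ and has midpoint $\frac32$, so the claim follows from the convexity of $y\mapsto1/y$. Also $\int_0^1dx/L^2=1/(\mu+1)$. Therefore
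\begin{equation}\label{log2}
\zeta:=\int_{t_0}^t\frac{dt'}{r}<\log 2,\qquad \int_{t_0}^t\frac{dt'}{r^2}\le\frac{\mu}{(\mu+1)R_0}.
\end{equation}

\emph{Step 3: $Q>0$.} We have $D_2Q\ge-\frac12Q^2-m/r^2$. Let $\bar Q$ solve $D_2\bar Q=-\frac12\bar Q^2$ with initial value $m\mu/R_0$. Initially $Q\ge\bar Q$, so $\bar Q-Q\le m\int dt/r^2$. Since $m\le2$ and $\mu>1$,
\[Q\ge\frac{\mu}{R_0}\Big(\frac{2m}{2+m}-\frac m{\mu+1}\Big)>0 .\]

\emph{Step 4: $v>0$.} From \eqref{hv}, \eqref{hatP} and $0<\hat P\le m\le2$,
\[rD_1\Big(\log\hat P+\frac v2+\frac{h+v}m\Big)=\frac{(m-\hat P)(2-\hat P)}{2\hat P}\ge0.\]
Integrating from the outer edge and using $e^{-y}\ge1-y$ gives
\[\hat P\ge m-\tfrac m2v-(h+v-h_*).\]
Let $Y=h-v-h_*$. Along a 2-characteristic, \eqref{hv} and \eqref{cross} now yield
\[\frac{dv}{d\zeta}=-\Big(2+\frac m2\Big)v-Y+F,\qquad \frac{dY}{d\zeta}=mv,\qquad\text{with } F\ge0 .\]
Hence
\[v(\zeta)=v(0)\Gamma'(\zeta)-Y(0)\Gamma(\zeta)+\int_0^\zeta\Gamma'(\zeta-\zeta')F(\zeta')\,d\zeta',\qquad \Gamma(\zeta)=\frac{e^{-m\zeta/2}-e^{-2\zeta}}{2-m/2}.\]
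For $m=1,2$, both $\Gamma$ and $\Gamma'$ are positive on $(0,\log2)$. Except on the outer edge, $v(0)>0$ and $Y(0)<0$; on the shock, $Y=-g(M)-h_*$. By \eqref{log2}, $v>0$ in $\Sigma$ away from the outer edge.

\emph{Step 5: continuation.} On the outer edge $v=0$ and $P=m/r$, and the inner limit of $Q$ satisfies
\[D_2(Q-m/r)=-\tfrac12Q\,(Q-m/r).\]
So $Q>m/r$ and $v_r<0$ there. With Steps 3 and 4, this shows that $v\ge0$ and $Q\ge0$ persist beyond $t_1$. They therefore hold as long as the solution exists.

Now \eqref{Mode} gives
\[m\frac{M(M-1)}{(M+1)^2}\le\frac{dM}{ds}\le2m.\]
Moreover $0\le v\le M$, $P\le m/R$ and $D_2Q\le\frac12PQ$. By \eqref{Qsh} and (L2) the solution persists while $R>0$. The lower bound on $dM/ds$ shows that $M\to\infty$.
\end{proof}

\subsection{Strong shocks}
Let $n\ge2$ be arbitrary. Assume that at some time $t_1\ge0$
\begin{equation}\label{strong}
M\ge M_*,\qquad |P|\le\frac M{16R},\qquad Q\ge-\frac M{16R}\qquad\text{for all } r>R.
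\end{equation}
If $M_*$ is large, data in class (II) satisfy this with $t_1=0$. By Claim \ref{dia}, the flows of class (I) satisfy it shortly before collapse. Put $K(t)=\sup_{r>R(t)}|P(t,r)|$.

\begin{claim}\label{str}
If $M_*(n)$ is large enough and \eqref{strong} holds, then the solution persists until $R$ reaches zero, at a finite time $T$. Moreover $K\le C/R$ and $\int^TK\,dt<\infty$.
\end{claim}

\begin{proof}
Translate $t$ and rescale $(t,r)$ so that $t_1=0$ and $R(0)=1$. Write $M_1=M(0)$. Constants in this proof depend only on $n$. Suppose that on a time interval starting at $0$,
\begin{equation}\label{boot}
K\le\frac M{2R},\qquad \int_0^tK\,dt'\le\frac14 .
\end{equation}
This is true for a short time: by (L1), $P$ is bounded and $Q$ is bounded below, so \eqref{PQ} gives $K(0+)\le M_1/16$.

By \eqref{Mode} and \eqref{Qsh}, we have $\frac14\le dM/ds\le2m$, and $Q\ge mM/R$ on the shock. In particular
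\begin{equation}\label{timeleft}
t-t'\le R(t')/M(t')\qquad\text{for } t'<t.
\end{equation}

Consider the 2-characteristic leaving the shock at time $t_0$, and set $\mu=M(t_0)$, $R_0=R(t_0)$. By \eqref{cross}, $v\le\mu+\frac14$ along it, so
\begin{equation}\label{sep}
r\ge R(t)+\tfrac12(t-t_0).
\end{equation}
The shock needs a time at least $R_0/(4\mu)$ to reach $R_0/2$. Hence $r\ge C^{-1}(R+R_0/\mu)$ throughout. Since $dt\le|dR|/\mu$,
\begin{equation}\label{r2}
\int_{t_0}^t\frac{dt'}{r^2}\le\frac C{R_0}.
\end{equation}
While $Q>0$,
\begin{equation}\label{Qinv}
D_2Q^{-1}=\tfrac12-\tfrac12PQ^{-1}+mr^{-2}Q^{-2}.
\end{equation}
As long as $Q^{-1}\le3R_0/\mu$, this gives $Q^{-1}\le(1+\frac12+\frac38+C/\mu)R_0/\mu$. Thus, for $M_*$ large,
\begin{equation}\label{Qpos}
0<Q^{-1}\le3R_0/\mu .
\end{equation}

All other 2-characteristics start at $t=0$ with $Q\ge-M_1/16$. They lie outside the one with $t_0=0$, so $\int dt/r^2\le C$ along them. While $-M_1/8\le Q\le0$, the total decrease in $Q$ is at most $M_1/128+M_1/64+C$, by \eqref{PQ} and $t\le1/M_1$. This is less than $M_1/16$. Hence $Q\ge-M_1/8$ everywhere.

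Along a 1-characteristic, the integral of $\frac12(P-Q)$ over any subinterval is therefore at most $\frac18+\frac1{16}<\log2$. So for $t'<t$,
\begin{equation}\label{Pest}
|P(t)|\le2|P(t')|+2m\int_{t'}^t\frac{dt''}{r^2}.
\end{equation}
Every 1-characteristic starts at $t=0$ and has $r\ge R$. Thus
\[K(t)\le\frac{M_1}8+2m\int_0^t\frac{dt'}{R^2}\le\frac{M_1}8+\frac{2m}{M_1R}\le\frac M{4R}.\]
By Fubini's theorem and \eqref{timeleft},
\[\int_0^tK\,dt'\le\frac18+2m\int_0^t\frac{t-t'}{R(t')^2}\,dt'\le\frac18+2m\int\frac{ds}{M^2}\le\frac18+\frac{8m}{M_1}\le\frac15 .\]
This improves \eqref{boot}, which therefore holds throughout.

Finally, $D_2Q\le\frac12KQ$ where $Q>0$. So $Q$ is bounded above on compact time intervals in $t>0$ on which $R>0$. By \eqref{cross} $v$ is bounded there too, and (L2) completes the proof.
\end{proof}

\subsection{Asymptotics at collapse}
Let $\tau=T-t$. Claim \ref{str} and \eqref{Mode} give $dM/ds\to m$. Hence, as $t\uparrow T$,
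\begin{equation}\label{basic}
M\sim ms,\qquad \tau=\int_s^\infty\frac{e^{-s'}}{M}\,ds'\sim\frac RM,\qquad \tau\dot M\to m,\qquad\tau K\to0 .
\end{equation}
Since $f'(M)=(1+1/M)^2$, equation \eqref{Mode} can be written as
\[df(M)=\big(1-\tfrac1M\big)(m\,ds+P\,dt).\]
As $K$ is integrable, $f(M)=ms-m\int^sds'/M+\mathrm{const}+o(1)$. It follows first that $M=ms+O(\log s)$, and then that $m/M=1/s+O(s^{-2}\log s)$. Using $f(M)=M+2\log(ms)+o(1)$, we obtain
\begin{equation}\label{law}
M=ms-3\log s+\mathrm{const}+o(1).
\end{equation}

Give the 2-characteristic that leaves the shock at time $t_0$ the label $\ell=T-t_0$. We regard $\ell$ as a function of $(t,r)$, and keep the notation $\mu=M(t_0)$ and $R_0=R(t_0)\sim\mu\ell$. By \eqref{sep}, $r\ge\ell/2$ on this characteristic.

A backward 1-characteristic starting on or outside this curve remains outside it. So \eqref{Pest} bounds $P$ up to time $T$ in the outer region, and then $Q$ and $v$ are bounded there as well. By (L2) the flow in that region is piecewise smooth up to $t=T$.

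The following estimates hold uniformly along the characteristic as $\ell\to0$. From \eqref{Pest} with $t'=t_0$, together with \eqref{r2} and \eqref{basic},
\begin{equation}\label{Psmall}
P=o(1/\ell).
\end{equation}
By \eqref{r2} and the Cauchy-Schwarz inequality, $\int dt/r=O(\mu^{-1/2})$. So \eqref{cross} gives
\begin{equation}\label{vrho}
v=\mu+o(1),\qquad \rho=(1+o(1))\,\mu^2(R_0/r)^m .
\end{equation}
On the shock $Q\sim2m/\ell$, by \eqref{Qsh}. So \eqref{Qinv}, \eqref{r2} and \eqref{Qpos} give
\begin{equation}\label{Qas}
Q^{-1}=\frac\ell{2m}+\frac{t-t_0}2+o(\ell).
\end{equation}
At time $T$ the characteristic is located at
\[r=\int_{t_0}^T(1+M-v)\,dt=\ell+\int_{t_0}^T\tau\dot M\,dt+o(\ell)\sim n\ell .\]
In particular these curves fill a full interval $0<r\le r_0$ at $t=T$. There $rP\to0$ and $rQ\to2m$, so that $rh_r=\frac12r(P+Q)-m\to0$. Also $\mu\sim m\log(1/r)$, and \eqref{vrho} yields
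\begin{equation}\label{profile}
v(T,r)\sim m\log\frac1r,\qquad \rho(T,r)\sim n^{-m}\Big(m\log\frac1r\Big)^{n+1}\qquad\text{as } r\downarrow0 .
\end{equation}

\subsection{Higher derivatives}
Write $z^{(k)}=\partial_r^kz$ and $w^{(k)}=\partial_r^kw$.

\begin{claim}\label{high}
For each $k\ge1$ we have $|z^{(k)}|+|w^{(k)}|\le C_k\ell^{-k}$ for small $\ell$.
\end{claim}

\begin{proof}
The case $k=1$ is \eqref{Psmall} and \eqref{Qas}. The Jacobian $J=\partial r/\partial\ell$, at fixed $t$, equals $1+1/M$ on the shock and satisfies $D_2\log J=\frac12(Q-P)$. So $J$ is bounded above and below, and
\begin{equation}\label{D1l}
D_1\ell=-2/J\le-C^{-1}.
\end{equation}
Let $k\ge2$ and assume the claim for lower orders. Differentiating \eqref{zw} and using $r\ge\ell/2$,
\begin{align*}
D_1z^{(k)}&=(kv_r+\tfrac12P)z^{(k)}-\tfrac12Pw^{(k)}+O(\ell^{-k-1}),\\
D_2w^{(k)}&=(kv_r-\tfrac12Q)w^{(k)}+\tfrac12Qz^{(k)}+O(\ell^{-k-1}).
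\end{align*}

For the boundary values, give $z^{(j)}$ and $w^{(j)}$ weight $j$, and give $M/R$ and $1/R$ weight $1$. Consider polynomials in these quantities whose coefficients are smooth functions of $1/M\in[0,\frac12]$. By \eqref{ddt} and \eqref{Mode}, differentiation along the shock raises the weight of such a polynomial by one. Differentiating \eqref{Qsh} $k-1$ times, we find that $w^{(k)}$ equals a bounded multiple of $z^{(k)}$ plus a polynomial of weight $k$ involving only lower derivatives. Hence $|w^{(k)}|\le C|z^{(k)}|+C\ell^{-k}$ on the shock.

Let $A$ and $B$ be the suprema of $\ell^k|z^{(k)}|$ and $\ell^k|w^{(k)}|$ over $\{\ell_2\le\ell\le\ell_1,\ t\le T\}$. They are finite. The equation for $w^{(k)}$ has coefficients $O(1/\ell)$ and is integrated over a time at most $\ell$. Therefore $B\le C(1+A)$.

Since $Q>0$, we have $kv_r+\frac12P\le\frac{k+1}2|P|$. Integrate the equation for $z^{(k)}$ from the curve $\ell=\ell_1$, using \eqref{Psmall} and \eqref{D1l}. This gives $A\le C(\ell_1)+\vartheta(A+B)$, where $\vartheta\to0$ as $\ell_1\to0$. Fix $\ell_1$ small and let $\ell_2\to0$.
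\end{proof}

\noindent\textbf{Summing up:} The flow is piecewise smooth up to time $T$, except at the point $(T,0)$, and it obeys \eqref{law} and \eqref{profile}. By Claim \ref{high}, all derivatives of $h(T,\cdot)$ and $v(T,\cdot)$ with respect to $\log r$ are bounded near $r=0$. Since $rh_r\to0$, interpolation gives, for every $j\ge1$,
\begin{equation}\label{slow}
(r\partial_r)^jh(T,r)\to0,\qquad (r\partial_r)^jv(T,r)=O(1)\qquad\text{as } r\downarrow0.
\end{equation}

\section{Construction of the flow after collapse}\label{after}

In this section time is measured from collapse. Let $N=n+2$. We consider data $\bar h=\log\bar\rho$ and $\bar v$ in $C^\infty(0,\infty)$ with
\begin{equation}\label{hyp}
\bar v\ge\eta^{-2},\qquad |(r\partial_r)^j\bar h|\le\eta,\qquad |(r\partial_r)^j\bar v|\le C_0\qquad(1\le j\le N+1).
\end{equation}
Constants below depend only on $n$ and $C_0$, and $\eta$ is small in terms of these. Define $\alpha=\alpha(t,r)\ge r$ and $V$ by
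\[\alpha=r+t\bar v(\alpha),\qquad V=\bar v(\alpha).\]
This is possible because $(\alpha-r)/\bar v(\alpha)$ increases from $0$ to $\infty$ with $\alpha$.

\begin{claim}\label{refl}
Data satisfying \eqref{hyp} generate a flow for all $t>0$ which is $C^1$ except across one entropy admissible 2-shock $r=S(t)$. Outside the shock,
\[v=V+O(\eta),\qquad \rho=(1+O(\eta))\,\bar\rho(\alpha)(\alpha/r)^m .\]
With $\alpha$ and $V$ evaluated on the shock, we have $S=(1+O(\eta))\,t/V$, and inside the shock
\[u=O(\eta/V),\qquad \rho=(1+O(\eta))\,\bar\rho(\alpha)V^{2n}.\]
If moreover $\bar v\to\infty$ and $(r\partial_r)^j\bar h\to0$ as $r\to0$, for $1\le j\le N+1$, then the factors $1+O(\eta)$ tend to $1$ as $(t,r)\to(0,0)$.
\end{claim}

The proof occupies the next three subsections.

\subsection{The incoming flow}
Use $(\alpha,r)$ as coordinates on the region $\mathcal O=\{\alpha V^{-3}\le r\le\alpha\}$. Then \eqref{zw} becomes
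\begin{equation}\label{side}
r\partial_rz+\nu_+\alpha\partial_\alpha z=\frac m{v+1},\qquad r\partial_rw+\nu_-\alpha\partial_\alpha w=-\frac m{v-1},
\end{equation}
where
\[\nu_\pm=\frac r\alpha\,\frac{v-V\pm1}{(v\pm1)(1-t\bar v'(\alpha))},\qquad t\bar v'(\alpha)=\Big(1-\frac r\alpha\Big)\frac{\alpha\bar v'(\alpha)}V .\]
Let $\bar z,\bar w$ be the initial values of $z,w$. The unknowns $\tilde z=z-\bar z(\alpha)$ and $\tilde w=w-\bar w(\alpha)$ vanish on $r=\alpha$, and $v-V=\frac12(\tilde z-\tilde w)$.

In the variables $(\log\alpha,\log r)$ they solve a diagonal system. For $|\tilde z|,|\tilde w|\le1$, its speeds and right-hand sides are $O(1/V)$, together with their derivatives up to order $N$. The evolution variable $\log r$ ranges over an interval of length $3\log V$. So $\log\alpha$ changes by $O(V^{-1}\log V)$ along a characteristic, and characteristics traced back from $\mathcal O$ stay in $\mathcal O$ until they reach $r=\alpha$.

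Integrating the system and its derivatives along characteristics therefore gives a smooth solution on all of $\mathcal O$. The functions $\tilde z,\tilde w$ and their derivatives up to order $N$, in the logarithmic variables, are $O(V^{-1}\log V)=O(\eta)$. This proves the assertions about the flow outside the shock.

Let $\mathcal N$ be the part of $\mathcal O$ where $\frac14\le rv/t\le4$. There $r/\alpha$ is comparable to $V^{-2}$. Set
\[H=\sigma-m\log t=\tfrac12(\tilde z+\tilde w)+\bar h(\alpha)+m\log V-m\log(1-r/\alpha).\]
On $\mathcal N$, \eqref{side} gives $r\partial_rv=O(V^{-1})$ and $r\partial_r\sigma=O(V^{-2})$ at fixed $\alpha$. Also $t\alpha_t/\alpha=1+O(V^{-1})$ and $r\alpha_r/\alpha=O(V^{-2})$, with bounded logarithmic derivatives. Returning to the variables $(t,r)$, we obtain on $\mathcal N$
\begin{equation}\label{up}
\begin{gathered}
|(t\partial_t)^i(r\partial_r)^jH|\le C\eta,\qquad |(t\partial_t)^i(r\partial_r)^jv|\le C\qquad(1\le i+j\le N),\\
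|r\partial_rH|\le Cv^{-2},\qquad |r\partial_rv|\le Cv^{-1}.
\end{gathered}
\end{equation}

\subsection{The problem behind the reflected shock}
From now on $H$ and $v$ denote the given functions above, evaluated at $(t,S(t))$, while $U=(h,\bu)$ is the unknown inner flow. Put
\[c=\dot S,\qquad \lambda=S/t,\qquad \omega=c-\lambda,\qquad \eps=1/v,\qquad \psi=1/(c+v).\]
Note that $\eps\le2\eta^2$.

Use the variables $\by=\bx/S$, in the unit ball $B$, and $\theta$, where $d\theta=dt/S$. A prime denotes $\partial_\theta$, and a subscript $k$ denotes $\partial_\theta^k$. With $\bb=\bu-c\by$ the equations are
\begin{equation}\label{inner}
h'+\bb\cdot\nabla h+\dv\bu=0,\qquad \bu'+\bb\cdot\nabla\bu+\nabla h=0,\qquad \lambda'=\lambda\omega .
\end{equation}
The jump conditions \eqref{RH} become
\begin{equation}\label{bc}
u=c-\psi,\qquad h=H-m\log\lambda-2\log\psi\qquad\text{on }\partial B.
\end{equation}
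Lax's condition is $0<\psi<1$. The sum $h+u$ in \eqref{bc} is strictly increasing in $c$. So the Riemann invariant arriving at the shock determines $c$ and the other invariant, as the local theory requires.

To avoid starting at the singular point, fix $t_0>0$. Let $(H^0,v^0)$ be the value of $(H,v)$ at the point where $t=t_0$ and $rv=t$. Using a fixed cutoff function of $t/t_0$, modify $(H,v)$ so that it equals $(H^0,v^0)$ for $t\le t_0$ and is unchanged for $t\ge2t_0$. The bounds \eqref{up} persist on $\{\frac12\le rv/t\le2\}$, with constants independent of $t_0$.

For $t\le t_0$ the modified problem has an exact solution: $\bu=0$, $h$ is constant, and $c=\lambda=\psi$ is the positive root of $c(c+v^0)=1$. We continue this smooth solution by (L2) and estimate
\[X=\|\nabla h\|_{H^{N-1}}+\|\bu\|_{H^N}+\sum_{k=1}^N\|U_k\|_{H^{N-k}}+\sum_{k=0}^{N-1}|\omega_k|+|\lambda-\eps| .\]
The norms are over $B$. Measure is normalized so that $\partial B$ has measure $1$ and $B$ has measure $1/n$, and $\|\cdot\|$ is the $L^2$ norm. For $t\le t_0$ we have $X=O(\eps^3)$.

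\subsection{The a priori estimate}
We show that
\begin{equation}\label{apriori}
X\le\sqrt\eta\,\eps\ \text{ up to a given time}\quad\Longrightarrow\quad X\le C\eta\eps\ \text{ up to that time}.
\end{equation}

\emph{Step 1: boundary values.} Under the hypothesis of \eqref{apriori}, $\lambda$, $c$ and $\psi$ all equal $\eps(1+O(\sqrt\eta))$. For $1\le k\le N$ we have $\lambda_k=\lambda\omega_{k-1}+O(\eps^3)=O(\eps^2)$.

Along the shock, $\partial_\theta=\lambda\,t\partial_t+c\,r\partial_r$. So \eqref{up} gives, for $2\le k\le N$,
\[v_1=O(\eps),\qquad H_1=O(\eta\eps),\qquad v_k=O(\eps^2),\qquad H_k=O(\eta\eps^2).\]
It follows that $\eps'=O(\eps^3)$, $(\log\psi)_1=O(\eps^2)$, and $(\log\psi)_k=-\psi\omega_k+O(\eps^3)$. Differentiating \eqref{bc}, we find on $\partial B$
\begin{equation}\label{low}
u=\omega+\lambda-\eps+O(\eps^3),\qquad u_1=\omega_1+O(\eps^2),\qquad h_1=-m\omega+O(\eta\eps),
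\end{equation}
and, for $2\le k\le N$,
\begin{equation}\label{bk}
u_k=\omega_k+\lambda\omega_{k-1}+O(\eps^2|\omega_k|+\eps^3),\qquad h_k=-m\omega_{k-1}+2\psi\omega_k+O(\eta\eps^2).
\end{equation}

\emph{Step 2: energy.} Let $2\le k\le N$. The derivative $U_k$ solves the first two equations of \eqref{inner} with the forcing
\[F_k=-\sum_{j=1}^k\binom kj\bb_j\cdot\nabla U_{k-j}.\]
Since $N-1>n/2$, the Sobolev product estimates give
\begin{equation}\label{prod}
\|F_k\|\le C\eta\eps^2+C\sqrt\eta\,\eps|\omega_k|,\qquad \|(\bb\cdot\nabla U)_j\|_{H^l}\le C\eps^2\quad(j+l\le N-1).
\end{equation}
The normal component of $\bb$ on $\partial B$ is $-\psi$. Hence
\[\tfrac12(\|U_k\|^2)'+\tfrac12\int_B(nc-\dv\bu)|U_k|^2+\Big[h_ku_k-\tfrac\psi2(h_k^2+u_k^2)\Big]_{\partial B}=\int_BF_k\cdot U_k .\]
Define
\[E=\tfrac12\|U_k\|^2-\tfrac m2\omega_{k-1}^2,\qquad G=\|U_k\|^2+\omega_{k-1}^2+\omega_k^2.\]
Inserting \eqref{bk}, and using $m+\frac12m^2=\frac12(n^2-1)$, we get
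\begin{equation}\label{energy}
E'+\frac\eps2\Big[n\|U_k\|^2-(n^2-1)\omega_{k-1}^2+3\omega_k^2\Big]\le C\sqrt\eta\,\eps G+C\eta\eps^2\sqrt G+C\eta^2\eps^3 .
\end{equation}

The negative terms are controlled by conservation of mass. Integrate the $(k-1)$st derivative of the first equation in \eqref{inner} over $B$. By \eqref{low}--\eqref{prod}, this gives $\int_Bh_k=-\omega_{k-1}+O(\eps^2)$. Therefore
\begin{equation}\label{coer}
\sqrt n\,|\omega_{k-1}|\le\|U_k\|+C\eps^2 .
\end{equation}
Since $n^2-1<n^2$ and $m<n$, there is $c_0>0$ such that the bracket in \eqref{energy} is at least $c_0G-C\eps^4$, and $E\ge c_0\|U_k\|^2-C\eps^4$.

Young's inequality and $E\le G/2$ now give $E'+c_1\eps E\le C\eta^2\eps^3$, with $c_1>0$. Initially $E=0$, and $\eps'=O(\eps^3)$. So $E\le C\eta^2\eps^2$, and
\begin{equation}\label{top}
\|U_k\|+|\omega_{k-1}|\le C\eta\eps\qquad(2\le k\le N).
\end{equation}

\emph{Step 3: the remaining terms.} A radial vector field is the gradient of a function vanishing on $\partial B$. By elliptic regularity its $H^{l+1}$ norm is controlled by the $H^l$ norm of its divergence. So \eqref{inner} and \eqref{prod} give, for $j+l\le N-1$,
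\begin{equation}\label{ell}
\|\nabla h_j\|_{H^l}+\|\bu_j\|_{H^{l+1}}\le C\|U_{j+1}\|_{H^l}+C\eps^2 .
\end{equation}
In particular $\|\nabla h_1\|+\|\bu_1\|\le C\eta\eps$.

By the trace and Poincar\'e inequalities, the boundary value of $h_1$ is within $C\eta\eps$ of its mean. That mean is $n\int_Bh_1=-nu|_{\partial B}+O(\eps^2)$. Comparing with \eqref{low}, and using $n-m=1$,
\[\omega=-n(\lambda-\eps)+O(\eta\eps),\qquad\text{so}\qquad(\lambda-\eps)'=-n\lambda(\lambda-\eps)+O(\eta\eps^2).\]
Thus $|\lambda-\eps|\le C\eta\eps$. Then $|\omega|+\|h_1\|\le C\eta\eps$ as well. With \eqref{top}, we now have $\|U_k\|\le C\eta\eps$ for all $1\le k\le N$. Induction on $l$ in \eqref{ell} proves \eqref{apriori}.

\emph{Step 4: conclusion.} For small $\eta$, \eqref{apriori} and (L2) show that the modified problem has a solution for all $t>0$, with $X\le C\eta\eps$. Since $N>n/2+2$, this bounds $U$ and $S$ in $C^2$ on compact time intervals in $(0,\infty)$, uniformly as $t_0\to0$. A subsequence converges to a $C^1$ solution of the unmodified problem.

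The limit has $\lambda=(1+O(\eta))\eps$, so $\alpha/S=(1+O(\eta))V^2$. The oscillation of $h$ over $B$ is $O(\eta\eps)$, and the density jumps by the factor $\psi^{-2}=(1+O(\eta))V^2$. This gives the stated formulas.

Finally, the estimates on a time interval $(0,t_2]$ use only \eqref{up} and $\eps\le2\eta^2$ on that interval. Under the last hypothesis of Claim \ref{refl}, these bounds hold with $\eta\to0$ as $t_2\to0$. The same is true of the bounds on $\tilde z,\tilde w$ as $\alpha\to0$. This proves Claim \ref{refl}. \qed

\subsection{Joining the two flows}\label{join}
Take a flow from Section \ref{before} and a small radius $r_1$. Using a fixed cutoff function of $r/r_1$, let $(\bar h,\bar v)$ equal $(h,v)(T,r)$ for $r\le r_1$, and the constant $(h,v)(T,r_1)$ for $r\ge2r_1$. By \eqref{profile} and \eqref{slow}, condition \eqref{hyp} holds with $C_0$ independent of $r_1$ and with $\eta\to0$ as $r_1\to0$. So Claim \ref{refl} gives a flow for all $t>T$.

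The original state at time $T$ is piecewise smooth on $r\ge r_1/4$. It can be continued for a short time on $r\ge r_1/2$. By finite speed of propagation, this continuation agrees with the flow of Claim \ref{refl} on $r_1/2\le r\le3r_1/4$ for a short time. Together they continue the original flow to a time $T_1>T$.

Alternatively, keep the state $(\bar h,\bar v)$ at time $T$ and solve \emph{backward} for a short time on $r\ge r_1/2$. The result agrees with the original flow on the same annulus. Joining them there gives a flow for all $t\ge T-\tau_1$, for some $\tau_1>0$.

\medskip\noindent\textbf{Summing up:} The flow continues past collapse with one expanding shock. On that shock $\alpha\sim tV$. By \eqref{profile}, $V\sim m\log(1/t)$ and $\bar\rho(\alpha)\sim n^{-m}V^{n+1}$ as $t\downarrow0$. The density behind the shock is therefore asymptotic to $n^{-m}V^{3n+1}$.

\section{Similarity flows for the full range of exponents}\label{sim}

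We keep collapse at $t=0$ and use the ansatz of \cite{JT}, written as
\[\rho=|t|^\beta\Omega(\xi),\qquad u=\sgn(t)\,U(\xi),\qquad \xi=r/|t|,\]
with separate profiles for $t<0$ and $t>0$. Let $n\ge2$, $b=-\beta\in(0,m)$, $\kappa=m-b$, and $W=\xi-U$. For either sign of $t$,
\begin{equation}\label{ode}
U'=\frac{mU/\xi-b}{W^2-1},\qquad \frac{\Omega'}{\Omega}=WU' .
\end{equation}
The lines $U=b\xi/m$ and $W=1$ meet at $(\xi_*,U_*)=(m,b)/\kappa$. At this point the linearization of the vector field $(1-W^2,\,b-mU/\xi)$ has matrix
\[\begin{pmatrix}-2&2\\ \kappa b/m&-\kappa\end{pmatrix}.\]
Its eigenvalues are negative and distinct, and its eigenvectors are not vertical. So $U'$ has a finite limit along every orbit tending to $(\xi_*,U_*)$.

\subsection{The velocity for $t<0$}
Let $\hat U$ be the solution that is regular at the origin, with $\hat U'(0)=b/n$. As long as $\hat U<b\xi/m$ and $0<\hat W<1$, we have $(\xi^m\hat U)'>b\xi^m$. Hence
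\begin{equation}\label{What}
0<\hat W<(1+\kappa)\xi/n .
\end{equation}
The graph cannot cross $U=b\xi/m$, where $U'=0$. Nor can it reach $W=1$ for $\xi<\xi_*$, since $U'\to+\infty$ there. So it ends at $(\xi_*,U_*)$.

The first equation in \eqref{ode} is regular in the variable $1/\xi$. Thus each value of $U(\infty)$ determines one solution. Take $U(\infty)=v_*\ge U_*$ and decrease $\xi$. Then $U$ increases until it crosses $U=b\xi/m$, at some $\xi>\xi_*$. After that it is trapped between this line and $W=1$, for the same two reasons as above. So it too ends at $(\xi_*,U_*)$. With $\hat U$, it forms a Lipschitz profile on $[0,\infty)$.

\subsection{The velocity for $t>0$; the reflected shock}
Let $\tilde U$ be the solution with $\tilde U(\infty)=-v_*$, where $v_*$ is large. While $\tilde U\le-v_*/2$ and $\xi\ge1$, we have $|\tilde U'|\le C/(\xi(\xi+v_*))$. The integral of this bound is $O(v_*^{-1}\log v_*)$. Hence $\tilde U(\xi_*)<0$, and $\tilde W\hat W>1$ at $\xi_*$.

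For $\xi<\xi_*$, as long as $\tilde W>1$, we have $\tilde U'<0$ and so $\tilde W<\xi+v_*$. As $\xi$ decreases, either $\tilde W$ reaches $1$ at a point where $\hat W<1$, or the solution extends to $\xi=0$, where $\hat W\to0$. In both cases $\tilde W\hat W=1$ at some $\xi_s\in(0,\xi_*)$. By \eqref{RH}, this is the location of an admissible 2-shock from $\tilde U$ to $\hat U$.

Uniqueness of $\xi_s$ was left open in \cite{JT}. Both profiles satisfy $W'=1+(mW/\xi-\kappa)/(W^2-1)$. At any point where $\tilde W\hat W=1$, this and \eqref{What} give
\[\big(\log(\tilde W\hat W)\big)'=(1+\kappa)\Big(\hat W+\frac1{\hat W}\Big)-\frac m\xi>\frac{n-m}\xi>0 .\]
So there is only one such point. This argument applies to every outer profile $\tilde U$, including those of \cite{JT}.

\subsection{The density; sharpness}
By \eqref{ode}, $\Omega'/\Omega$ is locally bounded on each smooth piece, and equals $\beta/\xi+O(\xi^{-2})$ at infinity. Normalize $\Omega\sim\xi^\beta$ for both signs of $t$, and use \eqref{RH} at $\xi_s$. Then $\rho(0,r)=r^\beta$, and $\rho$ is comparable to $(r+|t|)^\beta$ everywhere.

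Conversely, consider any radial flow with bounded velocity that is locally Lipschitz for $-1\le t<0$ and continuous up to $t=0$ for $r>0$. The backward 1-characteristic from $(0,r)$ stays within radius $r+C|t|$. For $r\le1$, \eqref{zw} then gives
\[z(0,r)\le C-m\int_{-1}^0\frac{dt}{r+C|t|}\longrightarrow-\infty\qquad\text{as } r\to0 .\]
Hence $r^m\rho(0,r)\to0$, which excludes $\beta\le-m$.

\section{The converging-diverging flows as weak solutions}\label{weak}

As in \cite{JT}, a \emph{weak solution} satisfies \eqref{euler} in distributions, has $\rho|\bu|^2\in L^1_{loc}$, and has $\rho$ and $\rho\bu$ continuous in time with values in $L^1_{loc}(\RR^n)$. We call it an \emph{entropy solution} if also
\[\partial_t\mathcal E+\dv\big((\mathcal E+\rho)\bu\big)\le0,\qquad \mathcal E=\tfrac12\rho|\bu|^2+\rho\log\rho .\]
Away from the point of collapse our flows are locally bounded and piecewise $C^1$, and their shocks satisfy \eqref{RH} and Lax's condition. So only that point needs attention.

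For the flows of Sections \ref{before} and \ref{after}, near the point of collapse,
\[\rho\ge C^{-1},\qquad \rho+|u|\le C\big(\log(1/r)\big)^{4n}.\]
Before collapse this follows from \eqref{vrho} and $\ell/2\le r\le2R_0$. After collapse it follows from Claim \ref{refl} and \eqref{profile}.

Thus, for these flows and for those of Section \ref{sim}, all the densities and fluxes above are $O(r^{-b})$ for some $b<m$. Dominated convergence gives the required continuity and integrability. Now multiply a test function by a cutoff in $|\bx|$ that vanishes for $r\le\delta$ and equals $1$ for $r\ge2\delta$. The derivative of the cutoff contributes $O(\delta^{m-b})$, which tends to zero with $\delta$. So the equations and the entropy inequality hold across the point of collapse.

We have proved the following two theorems.

\begin{theorem}\label{main}
Consider \eqref{euler} with $a=1$, and radial data equal to $(\rho,u)=(1,0)$ for $r<1$. For $r>1$ assume either that $n\in\{2,3\}$ and the gas is at rest with any constant density larger than $1$, or that $n\ge2$ and the data belong to the open class \emph{(II)}. Let $m=n-1$.

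Then there are times $0<T<T_1$ and a radial entropy solution on $[0,T_1)\times\RR^n$. Its pressure is locally bounded away from zero, it is piecewise $C^1$ away from the point $(T,0)$, and it has the following properties.
\begin{itemize}
\item[(a)] For $0<t<T$ there is exactly one shock, $r=R(t)$, and the gas inside it is undisturbed. As $t\uparrow T$ we have $R\to0$, and for some constant $C$,
\[M=-\dot R=m\log\frac1R-3\log\log\frac1R+C+o(1).\]
Just behind the shock, $\rho=M^2$ and $u=-M+1/M$.
\item[(b)] At collapse both velocity and density are unbounded:
\[u(T,r)\sim-m\log\frac1r,\qquad \rho(T,r)\sim n^{-m}\Big(m\log\frac1r\Big)^{n+1}\qquad\text{as } r\downarrow0.\]
\item[(c)] For $T<t<T_1$ there is exactly one shock, $r=S(t)$, and it expands. With $\Lambda=m\log\frac1{t-T}$ we have, as $t\downarrow T$,
\[S(t)\sim\frac{t-T}{\Lambda},\qquad \rho(t,r)\sim n^{-m}\Lambda^{3n+1}\quad\text{uniformly for } r<S(t).\]
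\item[(d)] For each small $\tau_1>0$, the state at time $T-\tau_1$ can be changed outside a ball so that it is bounded and generates an entropy solution for all $t\ge T-\tau_1$. This global solution coincides with the original one near $(T,0)$, and has a single shock at each time $t\ne T$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{simthm}
Let $n\ge2$ and let $\beta$ be any number in $(1-n,0)$. For every sufficiently large $v_*$, system \eqref{euler} with $a=1$ has a radial similarity entropy solution on $\RR\times\RR^n$ with
\[\rho(0,r)=r^\beta,\qquad u(0,r)=-v_*.\]
It has positive density and bounded velocity, and it is locally Lipschitz for $t<0$. For $t>0$ it has one expanding shock, whose position is uniquely determined by the inner and outer velocity profiles.

For $\beta\le1-n$, no radial flow with bounded velocity that is locally Lipschitz for $t<0$, and continuous up to $t=0$ for $r>0$, has $\rho(0,r)=r^\beta$.
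\end{theorem}

\section{Final remarks}\label{final}

First, the velocity in Theorem \ref{main} grows as fast as it can. Consider any piecewise smooth radial flow containing only 1-shocks, whose data are bounded, and uniform and at rest outside a ball. Backward 1-characteristics meet no shocks, and $z$ decreases along 1-characteristics. So $\rho e^v\le Cr^{-m}$ on bounded sets. If the density is bounded below, then $v\le m\log(1/r)+C$. Part (b) attains this bound to leading order, including the constant $m$.

Next, the jump in class (I) may be arbitrarily small. Hence for $n=2,3$ there is no $L^\infty$ bound on either density or velocity, even for data that are arbitrarily close to a constant state in $L^\infty$.

Finally, we note what has not been proved. Claim \ref{dia} uses $m\le2$, so for $n\ge4$ the diaphragm problem is covered only for large density ratios, through class (II). The unmodified flows are continued only for a short time past collapse; global existence is obtained after the change of data in part (d). We do not claim that the continuation is unique among entropy solutions, and we have not considered non-radial perturbations.

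\end{document}
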